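\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Bernoulli geodesic flows]{Bernoulli geodesic flows on manifolds
with vanishing rational Pontryagin classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 37D25; Secondary: 37D40, 53D25, 57R20.}
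\keywords{Geodesic flow, ergodicity, infinitesimal Lyapunov function,
cone manifold, Pontryagin classes.}

\begin{abstract}
We prove that every closed connected manifold of dimension at least
two whose rational Pontryagin classes vanish carries a smooth
Riemannian metric with Bernoulli geodesic flow. This includes all
rational homology spheres, all real projective spaces and all simply
connected five-manifolds.

The metrics are locally products of surfaces and intervals, and their
ergodicity comes from an infinitesimal Lyapunov function which is a
sum over the factors. We also show that the vanishing of the rational
Pontryagin classes is necessary and sufficient for a metric of this
local form to exist.
\end{abstract}

\maketitle

\section{Introduction}

Geodesic flows in negative curvature have been the model ergodic
systems since the work of Hopf and Anosov. Negative curvature
restricts the topology severely, but no topological obstruction to
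ergodicity itself is known. Whether every closed manifold of dimension
at least two admits a metric with ergodic geodesic flow is one of the
problems in the list of Burns and Matveev \cite{BM}.

The answer is positive for surfaces; the case of the sphere is due to
Donnay \cite{Do}, and analytic examples were found by Burns and Gerber
\cite{BG89}. Katok and Burns \cite{KB} treated all three-manifolds,
starting from hyperbolic structures on knot complements. Burns and
Gerber \cite{BG94} then obtained all products whose factors have
dimension at most three. Recently Burns, Gedeon and Ruan \cite{BGR}
constructed Bernoulli geodesic flows on arbitrary products of spheres.

The basic tool in this subject is an infinitesimal Lyapunov function,
that is, an indefinite quadratic form which increases under the
derivative of the flow. It was developed by Lewowicz \cite{Le},
Wojtkowski \cite{Wo} and Katok--Burns \cite{KB}. Araujo and Salgado
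\cite{AS} work with such forms on the whole tangent space, instead of
the normal bundle of the flow, and read the invariant splittings from
their growth. We also work on the whole tangent space, where
the form $\langle Y,Y'\rangle$, evaluated on Jacobi fields, is
additive over the factors of a Riemannian product. Its monotonicity
can therefore be checked one surface at a time, even if the product
decomposition changes along the geodesic.

Two problems remain. The first is to decide which manifolds carry
metrics that are locally products of surfaces; we solve it completely.
The second is that such metrics have many flats, and one has to show
that almost no geodesic stays in them. As a result we answer the
question above for all manifolds with vanishing rational Pontryagin
classes, in every dimension and with any fundamental group. We do not
answer it for the remaining manifolds, and Theorem~\ref{B} shows that
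they require metrics of a different kind.

\subsection{Preliminary definitions}

Manifolds and maps are $C^\infty$ unless stated otherwise. For
$m\ge3$, let $C_m$ be the plane, with its usual smooth structure and
the cone metric $dr^2+(m/4)^2r^2d\theta^2$. It is a union of $m$
Euclidean quadrants. Their axes define, away from the apex, a parallel
pair of orthogonal directions, which we call the \emph{cross}. Near
any point other than the apex we use the cross to regard $C_m$ as a
product of two lines. The apex always counts as a singular point, so
$C_4$ is a plane with a marked point.

A \emph{model space} is a finite product of cones and lines. A
\emph{local symmetry} is a diffeomorphism between open subsets of
model spaces which locally permutes the factors and acts on each of
them by an isometry preserving apex and cross.

\begin{definition}
A \emph{cone structure} on a smooth manifold is a smooth atlas with
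values in model spaces whose transition maps are local symmetries. A
manifold with a cone structure is a \emph{cone manifold}. A cone
structure in dimension $n$ is \emph{linked} if there is a Euclidean
cube, with edges along the cross, in which the singular set consists
of $n-1$ non-empty marked sets
\[
 \{x_i=a_i,\ x_{i+1}=b_i\},\qquad 1\le i<n,
\]
where $b_i\ne a_{i+1}$.
\end{definition}

\subsection{Statement of the results}

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$,
and ergodic properties refer to the Liouville measure.

\begin{maintheorem}\label{A}
If the rational Pontryagin classes of $M$ vanish, then $M$ has a
$C^\infty$ Riemannian metric whose geodesic flow is Bernoulli. Its
Lyapunov exponents transverse to the flow are non-zero almost
everywhere.
\end{maintheorem}

This follows at once from the next two results.

\begin{maintheorem}\label{B}
The following are equivalent.
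\begin{enumerate}
\item The rational Pontryagin classes of $M$ vanish.
\item $M$ has a linked cone structure.
\item $M$ has a smooth Riemannian metric which is locally a product of
surfaces and intervals.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{C}
The metric of a linked cone structure on $M$ can be changed, in an
arbitrarily small neighborhood of the singular set, into a smooth
metric with the properties stated in Theorem~\ref{A}.
\end{maintheorem}

The signature theorem and Poincar\'e duality give the following cases.

\begin{maincorollary}
There is a Bernoulli geodesic flow on every rational homology sphere
of dimension at least two, on every closed four-manifold which is
non-orientable or has signature zero, and on every closed orientable
five-manifold with first Betti number zero.
\end{maincorollary}

\subsection{Examples}

\begin{example}
Theorem~\ref{A} applies to exotic spheres, spherical space forms,
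compact connected Lie groups and the Wu manifold $SU(3)/SO(3)$. There
is no condition on the Stiefel--Whitney classes, nor on any other
torsion invariant.
\end{example}

\begin{example}
The hypothesis is preserved by products, connected sums, finite covers
and quotients by free actions of finite groups. In particular it holds
for all the manifolds treated in \cite{BG94,BGR,Do,KB}. It fails for
$\mathbb{CP}^k$ and $\mathbb{HP}^k$ when $k\ge2$.
\end{example}

\subsection{Organization of the text}

In Section~\ref{s2} we embed $M$, with trivial normal bundle, in a
cone manifold of large dimension. In Section~\ref{s3} we lower this
dimension one step at a time and prove Theorem~\ref{B}. The smooth
metric and its Lyapunov function are described in Section~\ref{s4}.
Theorem~\ref{C} is proved in Section~\ref{s5}.

\section{Cone manifolds with prescribed tangent bundle}\label{s2}

We write $\{X,Y\}$ for the group of stable homotopy classes of maps,
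$Q=\Omega^\infty\Sigma^\infty$, and $D_m\subset O(2)$ for the dihedral
group of order $2m$. We use three classical facts.

\begin{itemize}
\item (Segal \cite{Se73}, Becker \cite{Be}.) For a finite connected
complex $X$, the homomorphism $\{X,BO(2)\}\to\widetilde{KO}(X)$
induced by the universal plane bundle is onto.
\item (Barratt--Priddy--Quillen; see \cite{Se74,MS}.) The base point
component of $Q(BD_{m+})$ is the plus construction
$B(D_m\wr\Sigma_\infty)^+$. The infinite loop map to $BO$ determined
by $D_m\subset O(2)$ corresponds to the representations
$D_m\wr\Sigma_N\subset O(2N)$.
\item (Haefliger \cite{Ha}.) Let $\Gamma$ be the groupoid of germs of
a pseudogroup of diffeomorphisms of a manifold $T$. A map from a
manifold $\Omega$ to $B\Gamma$ determines a submersion
$p:V\to\Omega$ with a continuous section. Near the section, $V$ is
locally an open subset of $\Omega\times T$, with transition maps
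locally of the form $(x,y)\mapsto(x,\gamma(y))$, $\gamma$ in the
pseudogroup. The vertical tangent bundle along the section is the
pull-back of the universal normal bundle of $B\Gamma$.
\end{itemize}

\begin{lemma}\label{dihedral}
If the rational Pontryagin classes of $M$ vanish, then for some
$m,N\ge5$ its stable tangent bundle factors as
$M\to B(D_m\wr\Sigma_N)^+\to BO$.
\end{lemma}

Here the plus construction kills the commutator subgroup, which is
perfect and is normally generated by the alternating group $A_N$.

\begin{proof}
The Pontryagin character identifies $\widetilde{KO}(M)\otimes\QQ$ with
$\bigoplus_{i>0}H^{4i}(M;\QQ)$, so the stable class of $TM$ has finite
order. The reduced rational homology of $BO(2)$ is $\QQ$ in the
degrees $4,8,\dots$ and zero otherwise. Hence
$\{M,BO(2)\}\to\widetilde{KO}(M)$ is a surjection between finitely
generated abelian groups of equal rank, and $TM$ comes from an element
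$u$ of finite order.

Let $D=\bigcup_mD_m=\QQ/\ZZ\rtimes\ZZ/2$. The map
$B(\QQ/\ZZ)\to BSO(2)$ is a homology isomorphism modulo every prime.
By the Serre spectral sequence, so is $BD\to BO(2)$. The cofiber $Z$
of the latter map therefore has uniquely divisible reduced homology,
and $\{M,Z\}$ is a rational vector space. Thus $u$ lifts to
$\{M,BD\}$, and by compactness to some $\{M,BD_m\}$. Since $BD_m$ is a
stable summand of $BD_{m+}$, the second fact above gives a
factorization through $B(D_m\wr\Sigma_\infty)^+$. Compactness yields a
finite $N$.
\end{proof}

\begin{proposition}\label{embed}
If the rational Pontryagin classes of $M$ vanish, then $M$ embeds with
trivial normal bundle in a cone manifold $V$. Moreover, there are a
map $p:V\to\RR^d$ and $\rho>0$ such that, over each ball $O$ of radius
$\rho$, $V$ is an open subset of the product of $O$ with a disjoint
union of model spaces, and $p$ is the projection.
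\end{proposition}

\begin{proof}
Take $m,N$ from Lemma~\ref{dihedral}. Let $\Gamma$ be the groupoid of
germs of local symmetries of
\[
 T=C_m^N\ \sqcup\ (C_3\times\RR^{2N-2})\ \sqcup\ \RR^{2N}.
\]
The group $G=D_m\wr\Sigma_N$ acts on $C_m^N$, and its derivative at
the origin is the representation $G\subset O(2N)$. This gives a map
$BG\to B\Gamma$. We claim that it kills $A_N$ in the fundamental group.

A circle around the apex of $C_3$ is null-homotopic in $T$. Developing
it into $\RR^{2N}$ by germs in $\Gamma$, we see that it represents the
class of a quarter turn in a coordinate plane. So all these quarter
turns are trivial in $\pi_1(B\Gamma)$. They generate the signed
permutation matrices of determinant one. Now an element of $A_N$ fixes
the diagonal of $C_m^N$ pointwise. Its class is therefore conjugate to
the class of its germ at a non-singular diagonal point, and that germ
is a permutation matrix of determinant one. This proves the claim.

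Consequently the map extends to $BG^+$. The normal bundle of the
extension is stably the one in Lemma~\ref{dihedral}, because
$BG\to BG^+$ induces an isomorphism in $KO$-theory. We obtain a map
$M\to B\Gamma$ whose normal bundle $\nu$ is stably isomorphic to $TM$.

Embed $M$ in $\RR^d$, $d>2n$, with normal bundle $\nu_M$, and extend
the map over a tubular neighborhood $\Omega$. Haefliger's construction
gives $p:V\to\Omega$, and $V$ is a cone manifold, being locally
$\RR^d\times T$. A smooth approximation of the section embeds $M$ in
$V$ with normal bundle $\nu_M\oplus\nu$. This bundle is stably trivial
and has rank greater than $n$, so it is trivial. The last assertion
follows by shrinking $V$ around the compact set $M$.
\end{proof}

\section{Lowering the dimension - Proof of Theorem~\ref{B}}\label{s3}

In this section only a neighborhood of the compact set $M\subset V$
matters, and we shrink $V$ without further mention.

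\subsection{Walls and domains}

A \emph{flat coordinate} is the coordinate of a line factor in a
chart, and a \emph{plate} is a germ of one of its level sets. A
\emph{domain} is a closed submanifold $A\subset V$ of codimension zero
whose boundary is locally a plate. This boundary is a \emph{wall}, and
is itself a cone manifold. Over a relatively compact set a wall has a
metric product collar. The collar coordinate $h$, with $A=\{h\le0\}$
near the wall, defines the \emph{parallel} domains $\{h\le t\}$.

Two walls meet orthogonally except along common components. A finite
family of walls is in \emph{general position} if there are no common
components. This can always be arranged by passing to nearby parallel
walls.

\begin{lemma}\label{round}
Let $A,A'$ be domains in general position, with collar coordinates
$h,h'$. The cone structure can be changed in an arbitrarily small
neighborhood of $\partial A\cap\partial A'$ so that $A\cap A'$ and
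$A\cup A'$, with rounded corners, become domains. Near the new walls,
the differentials of their collar coordinates are non-negative
combinations of $dh$ and $dh'$. Any given finite family of other walls
in general position is preserved, together with thin collars.
\end{lemma}

\begin{proof}
A neighborhood of $\partial A\cap\partial A'$ is the product of this
set with the square $|h|,|h'|\le3w$. Remove the open central square
$|h|,|h'|<w$ and close the hole by the identifications
\[
 (-w,t)\sim(t,-w),\qquad (w,t)\sim(t,w),\qquad |t|\le w .
\]
The result is a disc with a cone structure. It has two singular points
of type $C_3$ and one of type $C_6$, and it is unchanged near its
boundary. The four half-axes now form two disjoint straight arcs,
which cut off the negative and the positive quadrant.

Identify this disc with the original square by a diffeomorphism equal
to the identity near the boundary. We choose it so that the two arcs
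and their nearby parallels become monotone roundings of the boundaries
of these quadrants. Taking the product with
$\partial A\cap\partial A'$ gives the new structure. If $w$ is small,
the other given walls and their thin collars meet the neighborhood in
unions of whole squares, so they are not affected.
\end{proof}

The lemma also applies if $A'$ is only a domain of $p^{-1}(O)$, where
$O$ is a ball in which $p(A)$ is relatively compact. The rounded
$A\cap A'$ is then a domain of $V$. We need this local version because
the holonomy permutes the flat coordinates, so that a plate need not
extend to an embedded wall of $V$. The following two properties of a
continuous map $p:V\to\RR^d$ will be carried through the induction.

\begin{itemize}
\item[$(R_\rho)$] For every ball $O$ of radius $\rho$, the plates
contained in walls of domains of $p^{-1}(O)$ are dense among all
plates of $p^{-1}(O)$.
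\item[$(S_\sigma)$] $V$ is covered by the interiors of domains whose
images under $p$ have diameter less than $\sigma$.
\end{itemize}

Both properties pass to a wall, by intersecting it with domains in
general position. Lemma~\ref{round} preserves $(S_\sigma)$, since a
finite cover can be included in the given family.

It also preserves the density in $(R_\rho)$, over a slightly smaller
ball, whenever $A$ and $A'$ are both defined over $O$. Indeed, a plate
$\{h=t\}$ or $\{h'=t\}$ with $|t|<w$ lies in a parallel of one of the
two new walls. We may disregard the levels $|t|=w$. Every other plate
is approximated by plates of old walls. Such a wall has finitely many
sheets parallel to $\partial A$ or $\partial A'$ in the bands
$|h|\le w$ and $|h'|\le w$. Slide these sheets out of the bands along
the collars, keeping the chosen plate fixed. The resulting domain
contains or misses each central square, so it defines a domain in the
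new structure.

A \emph{box} is a product, in a chart, of intervals and of
right-angled $m$-gons around apices of cones $C_m$, with sides along
the cross.

\begin{lemma}\label{boxes}
Assume $(R_\rho)$ and $(S_\sigma)$, with $\sigma\le\rho/10$. Given
finitely many sufficiently small boxes, one can enlarge them
arbitrarily slightly and change the cone structure so that
$(R_{\rho/4})$ and $(S_\sigma)$ hold and either of the following is
achieved.
\begin{enumerate}
\item For each facet of each box, there is a domain of $V$ which
agrees near the box with the half-space bounded by that facet.
\item The union of the boxes, with rounded corners, is a domain. At
each point of its wall, the outward conormal is a non-negative
combination of the outward conormals of the facets passing
arbitrarily near that point.
\end{enumerate}
\end{lemma}

\begin{proof}
We use intersections and unions, rounded by Lemma~\ref{round},
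together with closures of complements and unions of connected
components. Each use of a domain is made with a new parallel copy.

Let $B$ be one of the boxes, and let $B'$ and $B''$ be successively
larger boxes, contained in the interior of a domain $S$ given by
$(S_\sigma)$. Let $O$ be the ball of radius $\rho$ about a point of
$p(B)$. After a small displacement, each facet of $B$ and $B'$ lies in
the wall of a domain of $p^{-1}(O)$.

The walls associated with $B'$ cut $S$ into pieces, and $B'$ is a
union of some of these. Each piece is a component of an intersection
of $S$ with domains over $O$. Thickening these pieces slightly and
taking their union, we get a domain $E$ of $V$ with
$B\subset\operatorname{int}E$ and $E\subset\operatorname{int}B''$.

Now let $A$ be the domain associated with a facet $F$ of $B$. Its wall
cuts $B''$ along disjoint sheets, one of which contains $F$. Consider
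the pieces of $B''$ on the same side of this sheet as $B$; exactly one
of them is adjacent to the sheet. The intersection of each with $E$ is
a union of components of $E\cap A$ or of $\overline{E\setminus A}$.
Thicken these intersections slightly and take their union. We obtain
a domain $P_F\subset B''$ which lies in a slightly displaced
half-space of $F$ and agrees with it near $B$. This gives (1). For
(2), intersect the $P_F$ for each box and then take the union over the
boxes. The assertion on conormals follows from Lemma~\ref{round}.

Finally, the changes involving a domain defined only over $O$ take
place near $S$. A ball of radius $\rho/3$ which meets $p(S)$ is
contained in $O$. So the remarks preceding the lemma apply over every
such ball, and give $(R_{\rho/4})$.
\end{proof}

\subsection{Replacing a hypersurface by a wall}

\begin{proposition}\label{step}
Suppose that $M\subset V$ has positive codimension and trivial normal
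bundle, and that $(R_\rho)$ and $(S_\sigma)$ hold with
$\sigma\le\rho/10$. Then $M$ embeds with trivial normal bundle in a
cone manifold of dimension $\dim V-1$ satisfying $(R_{\rho/4})$ and
$(S_\sigma)$.
\end{proposition}

\begin{proof}
There is a regular level set $W=\{f=0\}$ containing $M$ with trivial
normal bundle. We carry $M$ along in the following isotopies of $W$.
First make $W$ transverse to all singular strata. Next let $\kappa$ be
the map which acts radially on every cone factor, collapses a very
small disc to the apex, and is the identity outside a disc twice as
large. It commutes with local symmetries. By transversality, zero
stays a regular value when we compose $f$ with the radial homotopy
from the identity to $\kappa$. Replacing $f$ by $f\circ\kappa$, we may
thus assume that \emph{$f$ does not depend on a cone factor near its
apex}.

Fix a compact neighborhood $K$ of $M$ and $\eta>0$ such that at each
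point of $K$ some flat coordinate satisfies $|\partial_if|>2\eta$. Let
$\beta$ be a smooth odd function, zero on $[0,\eta]$ and positive on
$(\eta,\infty)$. The vector field
\[
 \zeta=\sum_i\beta(\partial_if)\,\partial_i
\]
is well defined and smooth, and $\zeta f>0$ on $K$. If a facet of a
box has outward unit normal $\nu$ and $\partial_\nu f>-\eta$ on it,
then $\langle\zeta,\nu\rangle\ge0$ near that facet.

For each $x\in K$ with $f(x)\le0$ we define a box containing $x$ in
its interior, depending on a large constant $L$ and a small
$\delta$. In a cone factor where $x$ is within $4\delta$ of the apex,
take the $m$-gon with sides at distance $5\delta$ from the apex. Split
the other cone factors into lines. In a flat coordinate with
$|\partial_if(x)|\le\eta/2$ take $[x_i-\delta,x_i+\delta]$. Orient
each remaining flat coordinate so that $\partial_if(x)>\eta/2$, and
take $[x_i-L\delta,x_i+\delta]$; the facet at $x_i-L\delta$ is called
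a \emph{lower} facet.

All facets other than the lower ones satisfy $\partial_\nu f>-\eta$.
On the box we have $f\le C\delta+o(\delta)$, with $C$ independent of
$L$. On a lower facet we have
\[
 f\le C\delta-L\eta\delta/2+o(\delta)<0,
\]
if we fix $L$ large and then take $\delta$ small.

Cover $K\cap\{f\le0\}$ by the interiors of finitely many of these
boxes and apply Lemma~\ref{boxes}(2). In a fixed smaller neighborhood
of $M$, the resulting wall $W'$ lies in $\{0\le f\le2C\delta\}$. Lower
facets do not contribute to its conormal there, so $\zeta$ points
weakly outward along $W'$. Add to $\zeta$ a small multiple of an
outward field. The new field is strictly outward along $W'$ and still
increases $f$. Each of its orbits through a neighborhood of $M$ in $W$
then crosses $W'$ exactly once, and transversally. This identifies
that neighborhood with an open subset of the wall $W'$, as required.
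\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Assume (1) and take $V,p,\rho$ from Proposition~\ref{embed}. A line in
$C_m$ which misses the apex is embedded and separates the cone,
because the cone angle exceeds $\pi$. Hence $(R_\rho)$ holds. Let $c$
be the codimension of $M$ and fix $\sigma<4^{-c-2}\rho/10$. The
preimages of the coordinate half-spaces of $\RR^d$ are domains of $V$.
Intersecting them by Lemma~\ref{round}, we obtain $(S_\sigma)$ while
keeping $(R_{\rho/4})$. After $c$ applications of
Proposition~\ref{step} we have a cone structure on $M$ to which
Lemma~\ref{boxes} still applies.

Apply Lemma~\ref{boxes}(1) to a small Euclidean cube. We get closed
walls $H_1,\dots,H_n$ which meet orthogonally at a point, and this
point is necessarily non-singular. For each $i<n$ intersect a parallel
of $H_i$ with a parallel of $H_{i+1}$, choosing all $2n-2$ parallels
in general position and close to the original walls. Mark these
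intersections as singular sets of type $C_4$. The structure is now
linked, which proves (2).

To pass from (2) to (3), replace the metric near the apex of each
$C_m$ by a smooth $O(2)$-invariant one. Finally, assume (3). The
curvature form $\Omega$ is locally a direct sum of curvature forms of
surfaces, so $\operatorname{tr}\Omega^{2i}=0$ for all $i\ge1$. By
Chern--Weil theory the rational Pontryagin classes vanish.
\end{proof}

\section{The metric and its infinitesimal Lyapunov function}\label{s4}

\subsection{Caps}

The following surfaces are versions of the caps of Donnay \cite{Do}
and Burns--Gerber \cite{BG89}. We include the short proof of the
property we need.

\begin{lemma}\label{cap}
Let $\Delta\subset C_m$ be the open disc of radius $\epsilon$. There
is a smooth $O(2)$-invariant metric on $C_m$, equal to the cone metric
outside $\Delta$, with the following properties. Almost every geodesic
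leaves $\Delta$ in both time directions. If a geodesic segment
$\gamma:[a,b]\to C_m$ meets $\Delta$ and has its ends outside
$\Delta$, then every Jacobi field satisfies
\[
 \langle Y,Y'\rangle(b)\ge\langle Y,Y'\rangle(a),
\]
with equality only if $Y$ is a constant multiple of $\gamma'$.
\end{lemma}

\begin{proof}
Up to scale, the metric is $dr^2+F(r)^2d\theta^2$. On $[0,r_0]$ let
$F=\sin\psi(r)$, where $\psi$ is smooth and concave, $\psi(r)=r$ near
$0$, $\psi'>0$ on $[0,r_0)$, and $\psi=\pi/2$ from $r_0$ on. Continue
with $F=1$ on $[r_0,r_1]$, with $F''>0$ on $(r_1,r_2)$, and with
$F'=m/4$ from $r_2$ on. The disc $\Delta$ is $\{r<r_2\}$. A unit speed
geodesic escapes in both directions unless its Clairaut constant $c$
satisfies $|c|=1$.

For the tangential part of $Y$, the derivative of
$\langle Y,Y'\rangle$ is $|Y'|^2$. For the normal part $y$ we have
$(yy')'=y'^2-Ky^2$, which is non-negative on $\{r\ge r_0\}$. Its
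integral over an arc in $\{r_1<r<r_2\}$ is positive unless
$y\equiv0$.

It remains to consider a passage through $\{r<r_0\}$, which occurs
when $|c|<1$. It changes $(\theta,c)$ into $(\theta+\Theta(c),c)$.
On the circle $r=r_0$ we have $yy'=\delta\theta\,\delta c$, so $yy'$
changes by $\Theta'(c)\,\delta c^2$. For $0<c<1$, Clairaut's integral
and the substitution $\cot\psi=\sqrt{c^{-2}-1}\,\cos s$ give
\[
 \Theta(c)=2\int_0^{\pi/2}
 \omega\Big(\operatorname{arccot}\big(\sqrt{c^{-2}-1}\,\cos s\big)\Big)\,ds,
 \qquad \omega(\psi)=\frac{dr}{d\psi}.
\]
The function $\omega$ is non-decreasing by concavity, so
$\Theta'\ge0$. The other values of $c$ follow by symmetry and
continuity.
\end{proof}

Fix a linked cone structure on $M$ and a small $\epsilon$, and use
this metric in every cone factor. We obtain a smooth metric on $M$
which is locally a product of surfaces and intervals. The set where a
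given cone factor lies in $\Delta$ is a \emph{tube}. We take
$\epsilon$ so small that a cone factor remains a local factor along
any curve, for as long as its distance to the apex in the cone metric
is less than $3\epsilon$. The complement $M_0$ of the closed tubes is
flat. It is connected, since the singular set has codimension two. We
denote by $\phi^t$ the geodesic flow on $TM$, with all speeds allowed.

\subsection{Straightening charts}

A geodesic may lie in several tubes at once, and we do not yet know
that it ever visits $M_0$. We therefore need coordinates inside the
tubes.

Consider a vector such that each cone factor $a$ lying in
$\overline\Delta$ belongs to a geodesic of that factor which enters
$\Delta$ transversally, now or in the past. Almost every vector is of
this kind. Flow each such factor backward, separately, for a fixed
time $t_a$, until it lies just outside $\overline\Delta$. Flat
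coordinates and velocities then give a \emph{straightening chart}
$(q,v)\in\RR^n\times\RR^n$ on a neighborhood of the vector. Over $M_0$
these are the ordinary coordinates. In any such chart the flow is
$(q+tv,v)$. A translation of $q$ is called \emph{horizontal}. We set
\[
 \J(\delta q,\delta v)=\delta q\cdot\delta v .
\]

\begin{lemma}\label{mono}
Given two straightening charts, there is $t_*$ such that
\[
 \J(D\phi^t\xi)\ge\J(\xi),\qquad \xi\in T_xTM,
\]
whenever $t\ge t_*$, $x$ is in the first chart and $\phi^tx$ is in the
second. Over $M_0$ one may take $t_*=0$. Equality forces the Jacobi
field of $\xi$ to be parallel in each factor outside the tubes, and a
constant multiple of the velocity in each factor which crosses a tube
between the two charts.
\end{lemma}

\begin{proof}
The derivative of $\langle Y,Y'\rangle$ is the sum of the
corresponding derivatives in the local factors. The difference of the
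two values of $\J$ is the integral of this sum, except that at both
ends each factor $a$ is evaluated $t_a$ units of time earlier. At
those moments it is outside its tube. So the integral consists of
terms $\int|Y_i'|^2$ outside the tubes and of complete passages
through tubes, to which Lemma~\ref{cap} applies.
\end{proof}

\subsection{Classes of coordinates}

The description of the equality case is modeled on that of neutral
vectors in orthogonal cylindric billiards \cite{Sz}. Along almost
every geodesic each passage through a tube has finite duration, and no
flat coordinate outside a tube has zero velocity. Follow the
coordinate directions along such a geodesic. At each passage two
directions enter the tube and two leave it, and we declare these four
equivalent.

The classes $A$ of the resulting equivalence relation determine a
parallel orthogonal splitting $\bigoplus_AT_A$ along the geodesic. By
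construction, \emph{the geodesic never enters a tube whose two
directions belong to different classes}. Let $k(x)$ be the number of
classes and $v_A$ the component of the velocity in $T_A$. The speeds
$|v_A|$ are constant.

If we use only the passages completed before the present time, the
number of classes is non-increasing along the orbit. Since the flow
preserves a finite measure on each energy level, this number is almost
surely constant, and hence equal to $k(x)$. So the passages in any
past half-line already connect each class. The same holds for the
future.

Let $\N(x)$ be the span of the Jacobi fields $v_A$. In a chart these
are the horizontal vectors $(v_A,0)$. The Jacobi fields $v_A$ and
$tv_A$ span an invariant symplectic subspace with zero Lyapunov
exponents. Let $\D(x)$ be its symplectic complement, of dimension
$2(n-k)$. Vectors in $\D(x)$ satisfy $\delta v\cdot v_A=0$ for all
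$A$.

Suppose that equality holds in Lemma~\ref{mono}. Writing
$Y_i=\alpha_iv_i$, we see that $\alpha_i$ is constant between
passages and takes one value on the four directions of each passage.
Over a long enough segment this forces $\xi\in\N(x)$. By recurrence
and compactness, almost every $x$ in a chart therefore has a
neighborhood $U$, a time $t_0$ and a constant $c>0$ such that
$\phi^{-t_0}U$ lies in the same chart and
\begin{equation}\label{strict}
 \J(\xi)-\J(D\phi^{-t_0}\xi)\ge c|\xi|^2,
 \qquad y\in U,\quad \xi\in\D(y).
\end{equation}
Here $\D(y)$ is formed with the partition of the coordinates that
belongs to $x$. The corresponding inequality holds in forward time.

By Wojtkowski's criterion \cite{Wo}, an integrable symplectic cocycle
which is monotone and eventually strictly monotone has no zero
Lyapunov exponents. Applied to suitably spaced returns to a chart, it
gives $\D=E^s\oplus E^u$ almost everywhere, with both summands of
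dimension $n-k$.

\section{Ergodicity - Proof of Theorem~\ref{C}}\label{s5}

Our aim is to show that $k=1$ almost everywhere. Let $B\subset TM$ be
an invariant set of positive measure on which $k$ is constant and all
the speeds $|v_A|$ lie in a fixed compact subset of $(0,\infty)$. Lift
the measure on $B$ to the space of pairs $(x,\{T_A\})$, and let $K$ be
the support of the lift. It is a closed invariant set, and we may
assume that every point of $B$ lifts into it. Over a straightening
chart, $K$ is a disjoint union of relatively closed sets $K_\pi$, one
for each partition $\pi$ of the coordinates.

\begin{proposition}\label{horizontal}
Each $K_\pi$ is invariant under horizontal translations along segments
in the chart.
\end{proposition}

We first find curves of definite length in $K_\pi$. Constants below
are uniform on compact subsets of the chart. We write $N(v)$ for the
span of the vectors $v_A$, $A\in\pi$.

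\subsection{Neutral directions}

\begin{lemma}\label{neutral}
If $(q,v)\in K_\pi$, then $(q+e,v)\in K_\pi$ for all small
$e\in N(v)$.
\end{lemma}

\begin{proof}
For $y\in B$ and $\lambda=(\lambda_A)$ near $\mathbf 1=(1,\dots,1)$,
let $y_\lambda$ be obtained by multiplying each $v_A$ by $\lambda_A$.
Suppose that $y_\lambda$ belongs to $B$ and has the same splitting as
$y$. We claim that, while $t|\lambda-\mathbf 1|$ stays below a fixed
small constant, $\phi^ty_\lambda$ is obtained from $\phi^ty$ by
advancing each class $A$ for the time $(\lambda_A-1)t$ and multiplying
its velocity by $\lambda_A$.

This statement propagates from one product chart to the next. In a
factor contained in a single class, the two geodesics are
reparametrizations of each other. In a cone factor divided between two
classes, both avoid the tube. Since their distance is much smaller
than $\epsilon$, they are straight lines in a common flat chart of the
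cone. This proves the claim.

By Fubini's theorem and the Lebesgue density theorem, for almost every
$y\in B$ the set of such $\lambda$ has density one at $\mathbf 1$. By
Egorov's theorem and recurrence, almost every $x\in B$ admits times
$T_j\to\infty$ such that the convergence of densities is uniform over
the points $y_j=\phi^{-T_j}x$. Given a small $s=(s_A)$, we can
therefore choose admissible $\lambda^j$ for $y_j$ with
$T_j(\lambda^j-\mathbf 1)\to s$. The points
$\phi^{T_j}(y_j)_{\lambda^j}$ converge to $x+(\sum s_Av_A,0)$, with
the same partition as $x$. This proves the lemma for a dense subset of
$K_\pi$, and hence for all of it.
\end{proof}

\subsection{Stable and unstable directions}

\begin{lemma}\label{curves}
There are $C,\tau>0$ such that, for every $z\in K_\pi$, every
$e\in\RR^n$ and each sign, there is a Lipschitz curve $(q(s),v(s))$ in
$K_\pi$, starting at $z$ and defined for small $s\ge0$, with
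\begin{equation}\label{curve}
 \dot q-e\in N(v),\quad \dot v\perp N(v),\quad
 |\dot q|+|\dot v|\le C|e|,\quad
 \pm\,\dot v\cdot e\ge\tau|\dot v|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We treat the plus sign; the other follows by reversing time. By the
Arzel\`a--Ascoli theorem, and because the conditions are convex in the
derivatives, it suffices to construct the curves on a uniform interval
for almost every $x\in B$ with partition $\pi$.

We use Pesin theory \cite{BP}. Almost every $x\in B$ has an unstable
manifold $W$, tangent to $E^u$ at almost all of its points. By
absolute continuity and the Hopf argument, almost every point of $W$
is in $B$.

\smallskip
\emph{Tangent vectors.} A tangent vector to $W$ tends to zero in
backward time, and its base point returns to the chart along with
$x$. By Lemma~\ref{mono}, $\J\ge0$ on $TW$. Applying this a uniform
time $\tau$ earlier gives
\begin{equation}\label{cone}
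 \delta q\cdot\delta v\ge\tau|\delta v|^2\quad\text{on }TW.
\end{equation}
By \eqref{strict}, $\J$ is positive definite on $E^u$. Thus the
projection of $E^u$ to the $\delta v$ coordinate is injective, and its
image is $N(v)^\perp$.

When no coordinate of $v$ vanishes, $N(v)$ determines the partition.
Since $TW$ is continuous, the partition is almost everywhere constant
on a neighborhood of $x$ in $W$. By recurrence, every compact subset
of $W$ has a backward image in a neighborhood of this kind. Parallel
transport then gives a continuous splitting over all of $W$ which
agrees almost everywhere with the splitting into classes. So $W$ lifts
continuously into $K$, and $TW\subset\D$ everywhere.

\smallskip
\emph{Size of $W$.} We show that a path $c:[0,1)\to W$ of finite
length, which starts at $x$ and stays in a compact part of the chart,
converges in $W$. The argument follows \cite{BG89,KB}.

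Take $U,t_0$ as in \eqref{strict}. There are widely spaced times
$t_j\to\infty$ at which $\phi^{-t_j}x$ has partition $\pi$, lies in a
fixed compact subset of $U$, and has a local unstable manifold of a
fixed size. Put $\ell(s,t)=\J(D\phi^{-t}\dot c(s))^{1/2}$ whenever the
base point is in the chart. For each $s$ this quantity is
non-increasing along the times $0,t_1,t_1+t_0,t_2,\dots$ at which it
is defined. If $\phi^{-t_j}c([0,s])\subset U$, then \eqref{strict}
gives
\[
 \ell(s,t_j)-\ell(s,t_j+t_0)\ge c'\,|D\ph i^{-t_j}\dot c(s)|
\]
for a constant $c'>0$. Sum over $j$ and integrate in $s$. We find that
the lengths of the initial arcs of $\phi^{-t_j}c$ inside $U$ have a
finite sum. For large $j$ such an arc is too short to leave $U$, so it
is the whole path, and it lies in the local unstable manifold of
$\phi^{-t_j}x$. Hence $c$ converges in $W$.

\smallskip
\emph{The curves.} By \eqref{cone} and $\delta v\perp N(v)$, a tangent
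vector to $W$ with $\delta q\in N(v)$ belongs to $\N\cap\D=\{0\}$.
Counting dimensions, there is a unique tangent vector with
$\delta q-e\in N(v)$. It satisfies
$\delta v\cdot e\ge\tau|\delta v|^2$. Its norm is at most $C|e|$,
since $\D$ and $\N$ are uniformly transverse. An integral curve of
this continuous vector field on $W$ satisfies \eqref{curve}. By the
preceding step it continues until it leaves a compact part of the
chart, which takes a uniform amount of time.
\end{proof}

\subsection{Horizontal invariance}

A vector $\nu$ is an \emph{exterior normal} to a closed set $F$ at
$z\in F$ if $\nu\cdot(y-z)\le C|y-z|^2$ for all $y\in F$ near $z$.
Bony's theorem \cite{Bo} states that $F$ is invariant under the local
flow of every Lipschitz vector field orthogonal to all its exterior
normals.

\begin{proof}[Proof of Proposition~\ref{horizontal}]
Let $(a,b)$ be an exterior normal to $K_\pi$ at $(q,v)$. By Bony's
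theorem it suffices to prove $a=0$. Lemma~\ref{neutral} gives
$a\perp N(v)$. Let $b_0$ be the component of $b$ orthogonal to $N(v)$.
Fix $t>0$ and use Lemma~\ref{curves} with $e=a\pm tb_0$ and the same
sign.

Write $g=(v(s)-v(0))/s$. By \eqref{curve} and the Cauchy--Schwarz
inequality,
\[
 t\,g\cdot b_0\ge\tau|g|^2-|g||a|\ge-\frac{|a|^2}{4\tau}.
\]
Moreover $a\cdot(q(s)-q(0))=s\,a\cdot e+O(s^2)$ and
$g\cdot(b-b_0)=O(s)$. Insert these estimates in the definition of an
exterior normal, divide by $s$ and let $s\to0$. We get
\[
 |a|^2\pm t\,a\cdot b_0\le\frac{|a|^2}{4\tau t}.
\]
Adding the two inequalities and letting $t\to\infty$ gives $a=0$.
\end{proof}

\begin{proposition}\label{one}
Almost every geodesic meets $M_0$ and has $k=1$.
\end{proposition}

\begin{proof}
Otherwise we can choose $B$ as above so that either none of its
geodesics meets $M_0$, or $k\ge2$ on $B$. Take a typical point of $B$
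and its lift to $K$. Flowing one cone factor backward, with the others
fixed, is a horizontal motion in every straightening chart. By
Proposition~\ref{horizontal} we can move the factors out of their
tubes, one after another, without leaving $K$. We reach a point of $K$
over $M_0$ at which all coordinates of the velocity are non-zero. As
$K$ is a support, $B$ meets $TM_0$ in positive measure. This excludes
the first alternative.

Since $M_0$ is connected, Proposition~\ref{horizontal} lets us
parallel transport this point of $K$ into the cube in the definition
of a linked structure. If $k\ge2$, two consecutive directions $i,i+1$
of the cube lie in different classes. Translate the point within
$M_0$ until its geodesic is about to enter, transversally, the tube
around $\{x_i=a_i,\ x_{i+1}=b_i\}$. Nearby points of $B$ with the same
partition enter this tube as well, contrary to the definition of the
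classes.
\end{proof}

\subsection{The Bernoulli property}

We conclude with the criterion of Katok and Burns for contact flows,
stated for the form that we use.

\begin{theorem}[{\cite[Section 4]{KB}}]\label{KBthm}
Let $U$ be an open subset of the unit tangent bundle of a closed
smooth Riemannian manifold, and let $\J=\langle Y,Y'\rangle$ on
perpendicular Jacobi fields. Suppose that
$\J(D\phi^t\xi)\ge\J(\xi)$ for every orbit segment with both ends in
$U$. Suppose also that almost every point of $U$ is the beginning of
one such segment, and the end of another, for which the inequality is
strict for all $\xi\ne0$. Then each connected component of
$\bigcup_t\phi^tU$ is, up to a null set, an ergodic component. On it
the flow is Bernoulli and the transverse Lyapunov exponents are
non-zero.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $U$ be the unit tangent bundle of $M_0$. It is connected, and by
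Proposition~\ref{one} the connected set $\bigcup_t\phi^tU$ has full
measure. Lemma~\ref{mono} gives monotonicity. Since $k=1$ almost
everywhere, $\D$ is the space of all perpendicular Jacobi fields, and
\eqref{strict} and its forward version give strictness.
Theorem~\ref{KBthm} applies. This completes the proof of
Theorem~\ref{C}, and with it the proof of Theorem~\ref{A}.
\end{proof}

\end{document}
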